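\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\BLP}{BLP}
\DeclareMathOperator{\SBLP}{SBLP}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\MIX}[1]{\SA^{#1}_{\mathrm{sdp}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
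\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{The Collapse of the Mixed LP/SDP Hierarchy\\ for Promise CSPs through Ramsey Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the Sherali-Adams hierarchy collapses on promise constraint satisfaction problems (PCSPs) with finite templates, even when it is strengthened by a semidefinite constraint. If some level of this mixed hierarchy solves a PCSP, then so does singleton linear programming. Hence so does level $r+1$ of Sherali-Adams, where $r$ is the largest arity in the template.

The collapse follows from a lifting theorem with perfect completeness: one instance that fools singleton linear programming can be turned into instances that fool any prescribed level of the mixed hierarchy. The proof combines the partite construction of Ramsey theory with signed local distributions.
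\end{abstract}

\section{Introduction}\label{sec:intro}

When does a larger relaxation solve more problems? Hierarchies of linear and semidefinite programs accept fewer and fewer unsatisfiable instances as their level grows. It does not follow that each level solves a \emph{problem} on which the earlier ones fail. The \emph{constraint satisfaction problem} (CSP) is a setting in which this question can be made precise. Here a relational structure $\A$ is fixed, and one must decide whether an input structure $\X$ has a homomorphism to $\A$. For finite $\A$, the complexity of this problem is classified~\cite{Bulatov17,Zhuk20}, and so is the reach of the Sherali-Adams linear programming hierarchy~\cite{SA90}. It solves exactly the CSPs of bounded width, and a fixed low level already solves all of them~\cite{BK14,Barto16,TZ17}. In short, the hierarchy \emph{collapses}.

\emph{Promise CSPs} (PCSPs)~\cite{AGH17,BG21} form a much larger class. A template now consists of two structures $\A$ and $\B$, and the task is to tell the inputs that map to $\A$ from those that do not even map to $\B$. One example is to distinguish $3$-colourable graphs from graphs that are not $100$-colourable. Another is to distinguish satisfiable instances of $1$-in-$3$-SAT from instances having no not-all-equal solution. The second problem is solved by Sherali-Adams but does not have bounded width~\cite{AD22}, so the classification for CSPs does not extend to PCSPs. Nor does its proof, which relies on composing polymorphisms; the polymorphisms of a PCSP cannot be composed. This paper is about the following question.

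\medskip
\emph{Do convex hierarchies collapse on PCSPs, or does every level leave some problem for a higher one to solve?}
\medskip

\noindent
We answer it for Sherali-Adams and for the \emph{mixed} hierarchy of~\cite{KS09,RS09}, which adds to Sherali-Adams the constraint that the matrix of second moments be positive semidefinite. To our knowledge, no bound on the required level in terms of the arity was known for either of them.

\paragraph{Contributions}
There are three.

\medskip\noindent\textbf{(1) Collapse}
The \emph{singleton basic linear programming} algorithm ($\SBLP$) fixes one variable to one value, runs the basic linear programming relaxation ($\BLP$), and discards the value if the program is infeasible. We show that $\SBLP$ solves every finite PCSP that is solved by some level of the mixed hierarchy. Thus neither higher levels nor the semidefinite constraint solve any further problem. The result cannot be improved to $\BLP$, which fails already on $2$-colouring.

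\medskip\noindent\textbf{(2) Lifting with perfect completeness}
Let $\X$ be accepted by $\SBLP$, and let $k$ and $q$ be given. We construct an instance $\Y$ that is accepted by the $k$-th level of the mixed hierarchy, and that maps to a structure with at most $q$ elements only if $\X$ does. A lower bound against all constant levels therefore reduces to finding one instance that fools $\SBLP$.

\medskip\noindent\textbf{(3) Consequences}
Every finite PCSP of bounded width is solved by $\SBLP$. The templates on which the whole mixed hierarchy fails can be recursively enumerated. Together with a theorem of Zhuk~\cite{Zhuk25}, the collapse also describes the solvable templates by explicit polymorphism identities.

\paragraph{Organisation}
Section~\ref{sec:prelims} defines the relaxations and states the one external theorem used in the proof of the collapse. Section~\ref{sec:overview} states the results and outlines the argument. Section~\ref{sec:towers} sets up the Ramsey construction, which is then used in two different ways in Sections~\ref{sec:closed} and~\ref{sec:local}. Section~\ref{sec:collapse} derives the collapse and discusses its limits.

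\paragraph{Related work}
The Sherali-Adams hierarchy for PCSPs has been described in terms of tensors~\cite{CZ23minion} and of local reductions~\cite{DO24}. Barto, Hadek, and Zhuk~\cite{BHZ26} capture each of its levels by a minion. These descriptions depend on the level. The algorithm $\SBLP$ was studied for PCSPs in~\cite{CZ23clap}. The work closest to ours is that of Zhuk~\cite{Zhuk25}. He characterised the power of $\SBLP$, and showed that fixing a tuple of a constraint is no stronger than fixing a value of a variable. The idea of exploiting the finiteness of $\B$ through the Hales-Jewett theorem in order to compare algorithms is his. For CSPs, singleton arc consistency already solves all templates of bounded width~\cite{Kozik21}.

Lifting theorems are well known in approximation. Ghosh and Tulsiani~\cite{GT18} lift integrality gaps from $\BLP$ to Sherali-Adams, and Raghavendra and Steurer~\cite{RS09} lift them from the basic semidefinite relaxation to the mixed hierarchy. Both results allow a small fraction of the constraints to be violated in the lifted solution, so they do not apply to PCSPs.

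On the combinatorial side, we use the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR89}. Iterating it so that a local property improves in each round is an idea of Hubi\v{c}ka and Ne\v{s}et\v{r}il~\cite{HN19}. The Ramsey theorem that drives our construction is the recent Hales-Jewett theorem with prescribed variable density of Hubi\v{c}ka, Kone\v{c}n\'y, Soki\'c, and Todor\v{c}evi\'c~\cite{HKST26}.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$. All polytopes are nonempty and have rational vertices, and $\ri\cM$ is the relative interior of $\cM$.

\paragraph{Promise CSPs}
Unless stated otherwise, structures are finite and nonempty. They share a finite relational signature whose arities are at most $r$. The domain of $\X$ is $X$, and its elements are called \emph{vertices}. A \emph{constraint} of $\X$ is a symbol $R$ together with a tuple in $R^\X$. We write $\X\to\A$ if there is a homomorphism from $\X$ to $\A$. A \emph{partial homomorphism} is a map $f:S\to A$, with $S\subseteq X$, that satisfies every constraint whose vertices all lie in $S$.

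A \emph{template} is a pair $(\A,\B)$ with $\A\to\B$. Each of the tests below depends only on $\A$ and accepts every $\X$ with $\X\to\A$. A test \emph{solves} $\PCSP(\A,\B)$ if every instance that it accepts maps to $\B$. The structure $\A$ is fixed from now on.

\paragraph{Linear relaxations}
A \emph{fractional solution} of $\X$ is a family $\mu=(\mu_x)_{x\in X}$ of probability distributions on $A$ with the following property: for every constraint $(x_1,\dots,x_t)\in R^\X$, some distribution on $R^\A$ has marginals $\mu_{x_1},\dots,\mu_{x_t}$. We write $\mu(x,C)=\sum_{a\in C}\mu_x(a)$. A homomorphism $g:\Y\to\X$ pulls $\mu$ back to the fractional solution $g^*\mu=(\mu_{g(y)})_{y\in Y}$.

$\BLP$ accepts $\X$ if a fractional solution exists. $\SBLP$ accepts $\X$ if there are nonempty sets $A_x\subseteq A$, for $x\in X$, such that for all $x\in X$ and $a\in A_x$ some fractional solution $\mu$ has $\mu_x(a)=1$ and $\supp\mu_y\subseteq A_y$ for every $y$. Repeatedly discarding values decides this in polynomial time.

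\paragraph{Hierarchies}
A \emph{$d$-family} on $\X$ assigns to each $S\subseteq X$ with $|S|\le d$ a signed measure $T_S$ of total mass $1$ on $A^S$, in such a way that $T_{S'}$ is the marginal of $T_S$ whenever $S'\subseteq S$. The $k$-th level $\SA^k$ of Sherali-Adams accepts $\X$ if there is a $k$-family whose measures are nonnegative and supported on partial homomorphisms. The other usual conventions differ from this one only in how the levels are numbered.

Let $L(\X)$ be the vector space of formal sums $\ell=\sum_{x\in X}\ell_x$ of functions $\ell_x:A\to\R$. For a $d$-family $T$ with $d\geq1$ and $d\ge2$, respectively, set
\[
T[\ell]=\sum_{x\in X}\sum_{a\in A}T_{\{x\}}(a)\,\ell_x(a),
\qquad
T[\ell^2]=\sum_{x,y\in X}\ \sum_{f\in A^{\{x,y\}}}T_{\{x,y\}}(f)\,\ell_x(f(x))\,\ell_y(f(y)).
\]
The family is \emph{semidefinite} if $T[\ell^2]\ge0$ for all $\ell$. Subtracting a constant from $\ell$ then gives $T[\ell^2]\ge T[\ell]^2$. For $k\ge2$, the $k$-th level $\MIX{k}$ of the mixed hierarchy accepts $\X$ if the family in the definition of $\SA^k$ can be chosen semidefinite.

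\paragraph{Lines}
Let a finite group $G$ act transitively on a finite nonempty set $\Sigma$. A \emph{line} of length $N$ and density $w$ is a word $\kappa\in(\Sigma\sqcup G)^N$ having exactly $wN$ letters from $G$. The line is \emph{active} at $i\in[N]$ if $\kappa_i\in G$, and \emph{frozen} at $i$ otherwise. For $p\in\Sigma$, the point $\kappa(p)\in\Sigma^N$ has $i$-th letter $\kappa_ip$ if $\kappa$ is active at $i$, and $\kappa_i$ if it is frozen at $i$.

\begin{thm}[{\cite[Theorem~1]{HKST26}}]\label{thm:hj}
For $G$ and $\Sigma$ as above, every rational $0<w<1$, and every $q\in\N$, there is $N$ with the following property. For every colouring of $\Sigma^N$ with $q$ colours there is a line $\kappa$ of length $N$ and density $w$ such that $\{\kappa(p):p\in\Sigma\}$ is monochromatic.
\end{thm}

\section{Overview of Results and Techniques}\label{sec:overview}

Our main result is the following.

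\begin{thm}\label{thm:main}
For a finite template $(\A,\B)$ with arities at most $r$, the following are equivalent:
\begin{enumerate}
\item[(1)] $\SBLP$ solves $\PCSP(\A,\B)$;
\item[(2)] $\SA^{r+1}$ solves $\PCSP(\A,\B)$;
\item[(3)] $\SA^k$ solves $\PCSP(\A,\B)$ for some $k$;
\item[(4)] $\MIX{k}$ solves $\PCSP(\A,\B)$ for some $k$.
\end{enumerate}
\end{thm}

Only the implication from (4) to (1) is difficult. We prove it by replacing an instance with a much larger one that a small structure $\B$ cannot tell apart from it.

\begin{defn}
A \emph{$q$-lift} of $\X$ is a structure $\Y$ with a homomorphism $h:\Y\to\X$ having the following property. For every $c:Y\to[q]$ there is $c':X\to[q]$ such that each constraint of $\X$ is the image under $h$ of a constraint of $\Y$ on whose vertices $c=c'\circ h$.
\end{defn}

A $q$-lift of a $q$-lift is a $q$-lift. If $\Y$ is a $q$-lift of $\X$ and $c:\Y\to\B$ is a homomorphism with $|B|\le q$, then $c'$ is a homomorphism from $\X$ to $\B$.

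\begin{thm}\label{thm:lift}
If $\SBLP$ accepts $\X$, then for all $k\ge2$ and $q\in\N$ some $q$-lift of $\X$ is accepted by $\MIX{k}$.
\end{thm}

\begin{example}\label{ex:clique}
Let $\A$ be the triangle $\K_3$. Every clique $\K_n$ is accepted by $\SBLP$: give one vertex a colour, and give all the others the uniform distribution on the two remaining colours. Theorem~\ref{thm:lift} thus yields graphs of arbitrarily large chromatic number that are accepted by $\MIX{k}$. For Sherali-Adams, this conclusion was known~\cite{CZ25}.
\end{example}

The proof of Theorem~\ref{thm:lift} passes through an intermediate notion. A \emph{pin} is a pair $(x,C)$, where $x$ is a vertex and $C\subseteq A$; we write $(x,a)$ for $(x,\{a\})$. A fractional solution $\mu$ \emph{forces} the pin if $\mu(x,C)=1$, and \emph{allows} it if $\mu(x,C)>0$. A \emph{pattern} is a finite list of pins, possibly with repeated vertices. We say that $\mu$ \emph{forces} a pattern if it forces all of its pins. It \emph{witnesses} a pattern if it allows all of its pins and forces all but at most one of them.

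\begin{defn}
A polytope $\cM$ of fractional solutions is \emph{$K$-closed} if every pattern with at most $K$ pins that is witnessed by an element of $\cM$ is forced by an element of $\cM$.
\end{defn}

If $\SBLP$ accepts $\X$, the fractional solutions supported in the sets $A_x$ form a $1$-closed polytope. Theorem~\ref{thm:lift} therefore splits into two statements.

\begin{prop}\label{prop:closed}
If $\X$ has a $1$-closed polytope, then for all $K,q\in\N$ some $q$-lift of $\X$ has a $K$-closed polytope.
\end{prop}

\begin{prop}\label{prop:local}
Let $k\ge3$ and $q\in\N$. If $\D$ has a $2k$-closed polytope, then some $q$-lift of $\D$ is accepted by $\MIX{k}$.
\end{prop}

Both are proved with the same construction. We start from a satisfiable and highly symmetric structure $\bP_0$ that maps onto $\D$. We then treat the vertices $x$ of $\D$ one at a time, gluing copies of the current structure along the lines of a Hales-Jewett cube whose alphabet is the fibre over $x$. A solution of the old structure can be read through any coordinate $i$ of the cube. This works in every copy whose line is active at $i$. In the other copies the whole fibre over $x$ receives a single value, and we need a solution in which $x$ is pinned.

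For Proposition~\ref{prop:closed}, the point is that frozen coordinates are rare, so any few vertices can be sent simultaneously into the satisfiable structure $\bP_0$. This lets us force patterns that were only witnessed in $\D$. We first make room for one permanent extra pin, by induction on its probability under a reference solution. A further lift then raises $K$ by one.

For Proposition~\ref{prop:local}, the obstacle is that each step may cost a pin, and there are far more steps than available pins. We overcome it by subtracting, with a small negative coefficient, a solution that is constant on the whole cube. Since all lines have the same density, the pinned solutions then cancel exactly on every set of vertices that lies within one copy. Any other set of $d$ vertices meets each copy in at most $d-1$ of them. A new pin is thus needed only on smaller sets, and the recursion ends after boundedly many pins, however many steps there are. The negative coefficients are used only when at least $k$ pins are in place. The first $k$ pins serve to restore nonnegativity.

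\section{Partite towers}\label{sec:towers}

Fix $q\in\N$ and an instance $\D$ with $D=\{x_1,\dots,x_n\}$. A \emph{picture} is a structure $\bP$ with a surjective homomorphism to $\D$, always denoted by $h$. Its \emph{fibres} are the sets $h^{-1}(x)$. Groups act on pictures by automorphisms that preserve each fibre.

\paragraph{The base picture}
We use the standard way of turning fractional solutions into tuples~\cite{KOTYZ12,BBKO21}. Let $(\mu^\iota)_{\iota\in I}$ be a finite nonempty family of rational fractional solutions of $\D$. For each $\iota$ and each constraint, choose a rational distribution on the relevant relation of $\A$ with the required marginals. Let $m$ be a common denominator of all these data. Put $\Omega=I\times[m]$, and call $\{\iota\}\times[m]$ the \emph{block} $\iota$.

The vertices of $\bP_0$ over $x$ are the pairs $s=(x,\psi)$ where $\psi:\Omega\to A$ takes each value $a$ exactly $m\mu^\iota_x(a)$ times on each block $\iota$. We write $\omega(s)=\psi(\omega)$. A tuple $(s_1,\dots,s_t)$ belongs to $R^{\bP_0}$ if its image belongs to $R^\D$ and $(\omega(s_1),\dots,\omega(s_t))\in R^\A$ for all $\omega\in\Omega$. The following properties are immediate.
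\begin{enumerate}
\item[(B1)] Every constraint of $\D$ is the image of a constraint of $\bP_0$.
\item[(B2)] The group $G_0=\Sym(m)^I$ acts on $\bP_0$, transitively on each fibre.
\item[(B3)] Each $\omega\in\Omega$ is a homomorphism $\bP_0\to\A$. If $\omega$ is uniform in the block $\iota$, then $\omega(s)$ has distribution $\mu^\iota_{h(s)}$.
\end{enumerate}

\paragraph{The partite step}
Let a finite group $G$ act on a picture $\bP$, transitively on the fibre $\Sigma=h^{-1}(x)$. Let $w\in(1/2,1)$ be rational, and take $N$ from Theorem~\ref{thm:hj}. From now on, all lines have length $N$ and density $w$. The \emph{step at $x$} produces a picture $\bP'$ with domain
\[
H\ \sqcup\ \{(\kappa,s):\kappa\text{ a line},\ s\in P\setminus\Sigma\},\qquad\text{where }H=\Sigma^N.
\]
The set $H$ lies over $x$, and $(\kappa,s)$ lies over $h(s)$. Define $e_\kappa:P\to P'$ by $e_\kappa(p)=\kappa(p)$ for $p\in\Sigma$ and $e_\kappa(s)=(\kappa,s)$ otherwise. The constraints of $\bP'$ are the images of the constraints of $\bP$ under the maps $e_\kappa$. We call $e_\kappa(P)$ the \emph{copy} $\kappa$, and the vertices $(\kappa,s)$ its \emph{private} vertices. Since $G$ is transitive on $\Sigma$, every vertex lies in some copy.

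\begin{lem}\label{lem:step}
Each $e_\kappa$ is an isomorphism onto an induced substructure of $\bP'$. Moreover, a finite group $G'$ acts on $\bP'$, transitively on the fibre over each $y\neq x$ for which $G$ is transitive on the fibre of $\bP$ over $y$.
\end{lem}

\begin{proof}
The map $e_\kappa$ is an injective homomorphism. Suppose that a constraint coming from a copy $\kappa'\ne\kappa$ lies in the copy $\kappa$. Then it lies in $H$, and it can be written both as $\kappa'(\mathbf p')$ for a constraint $\mathbf p'$ of $\bP$ and as $\kappa(\mathbf p)$. As $w>1/2$, both lines are active at some $i$. Hence $\mathbf p=\kappa_i^{-1}\kappa'_i\mathbf p'$ is a constraint of $\bP$ too.

Let $G'=(G\wr\Sym(N))\times G$. An element $\gamma=(g_1,\dots,g_N;\sigma)$ of the first factor acts on words over $\Sigma\sqcup G$ by $(\gamma\kappa)_{\sigma(i)}=g_i\kappa_i$. For $g\in G$, let $\kappa g^{-1}$ be obtained by multiplying each letter of $\kappa$ that belongs to $G$ by $g^{-1}$ on the right. Let $(\gamma,g)$ send $u\in H$ to $\gamma u$, and $(\kappa,s)$ to $(\gamma\kappa g^{-1},gs)$. Then
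\begin{equation}\label{eq:action}
(\gamma,g)\,e_\kappa(s)=e_{\gamma\kappa g^{-1}}(gs)\qquad\text{for all }s\in P,
\end{equation}
so $G'$ acts by automorphisms. The first factor is transitive on lines, and the last claim follows.
\end{proof}

A \emph{tower} is a sequence $\bP_0,\dots,\bP_n$ in which $\bP_j$ is obtained from $\bP_{j-1}$ by the step at $x_j$, with some density $w_j$. By (B2) and Lemma~\ref{lem:step}, the group $G_j$ acting on $\bP_j$ is transitive on the fibres over $x_{j+1},\dots,x_n$, so every step is defined. The density $w_j$ may be chosen after $\bP_{j-1}$ has been built.

\begin{lem}\label{lem:ramsey}
In any tower, $\bP_n$ is a $q$-lift of $\D$.
\end{lem}

\begin{proof}
Colour $P_n$ with $q$ colours. By Theorem~\ref{thm:hj}, the fibre over $x_n$ is monochromatic in some copy of $\bP_{n-1}$. Repeating the argument inside that copy, and so on, we reach a copy of $\bP_0$ in which every fibre is monochromatic. Let $c'(x)$ be the colour of its fibre over $x$, and apply (B1).
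\end{proof}

Let $\Q$ be the picture obtained from $\bP_0$ by attaching, for each $s\in P_0$, a new copy $\D_s$ of $\D$ in which the vertex $h(s)$ is identified with $s$. Every vertex of $\Q$ lies in exactly one $\D_s$, and every constraint lies in $\bP_0$ or in some $\D_s$.

\begin{lem}\label{lem:proj}
Let $t\in\N$. There is a $q$-lift $\Y$ of $\D$ and a finite set $\Phi$ of homomorphisms $\varphi:\Y\to\Q$, each satisfying $h\circ\varphi=h$, such that any $t$ vertices of $\Y$ are mapped into $P_0$ by some $\varphi\in\Phi$.
\end{lem}

\begin{proof}
Take a tower with $w_1\cdots w_n>1-1/t$, and let $\Y=\bP_n$. We construct a random homomorphism $\varphi:\bP_j\to\Q$ with $h\circ\varphi=h$ that maps each given vertex into $P_0$ with probability at least $w_1\cdots w_j$. For $j=n$, a union bound then proves the lemma. For $j=0$, take the inclusion.

Given $\varphi$ on $\bP_{j-1}$, choose $i\in[N]$ uniformly and independently, and set $\varphi'(u)=\varphi(u_i)$ for $u\in H$. If $\kappa$ is active at $i$, set $\varphi'(\kappa,s)=\varphi(\kappa_is)$. If $\kappa$ is frozen at $i$, let $\D_{s'}$ contain $\varphi(\kappa_i)$, and let $\varphi'(\kappa,s)$ be the vertex of $\D_{s'}$ over $h(s)$. In the first case $\varphi'\circ e_\kappa=\varphi\circ\kappa_i$. In the second, $\varphi'\circ e_\kappa$ is $h$ followed by the isomorphism $\D\to\D_{s'}$. So $\varphi'$ is a homomorphism. Each line is active at $i$ with probability $w_j$, which gives the required bound.
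\end{proof}

\section{Closed polytopes}\label{sec:closed}

In this section we prove Proposition~\ref{prop:closed}. We shall use without comment that, if a convex combination of fractional solutions witnesses a pattern, then so does one of its terms. A map between structures acts on patterns by acting on their vertices.

Let $\cM$ be a $K$-closed polytope on $\D$, where $K\ge1$, and fix $\lambda\in\ri\cM$. The \emph{weight} of a pin $(x,C)$ is $\lambda(x,C)$. Build $\bP_0$ from the vertices of the polytope $\cM$, and take $\Y$ and $\Phi$ from Lemma~\ref{lem:proj} with $t=K+1$. The point $\lambda$ is a convex combination of all the vertices of $\cM$ with positive coefficients. By (B3), there is therefore a distribution $p$ on $\Omega$, with full support, such that
\begin{equation}\label{eq:p}
p\{\omega:\omega(s)\in C\}=\lambda(h(s),C)\qquad\text{for all }s\in P_0,\ C\subseteq A.
\end{equation}

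\begin{lem}\label{lem:witness}
Let $f$ be a pattern on $\bP_0$ such that $h(f)$ is witnessed by an element of $\cM$. Then some $\omega\in\Omega$ satisfies $\omega(s)\in C$ for all pins $(s,C)$ of $f$.
\end{lem}

\begin{proof}
Some vertex of $\cM$ witnesses $h(f)$. By (B3), the forced pins hold throughout its block, and the remaining pin holds somewhere in that block.
\end{proof}

Next, we assemble fractional solutions of $\Q$. Let $\emptyset\ne\Omega'\subseteq\Omega$, and put $C_s=\{\omega(s):\omega\in\Omega'\}$. For each $s\in P_0$, let $\cM_s\subseteq\cM$ be a polytope, viewed as a set of fractional solutions of $\D_s$. We call these data \emph{$L$-gluable} if the following conditions hold for every $s$.
\begin{enumerate}
\item[(G1)] All elements of $\cM_s$ force $(s,C_s)$, and for each $a\in C_s$ some element forces $(s,a)$.
\item[(G2)] Every pattern consisting of at most $L-1$ pins and one further pin on $s$ that is witnessed by an element of $\cM_s$ is forced by an element of $\cM_s$.
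\end{enumerate}
The \emph{glued polytope} $\cG$ consists of the families $\mu=(\mu_z)_{z\in Q}$ such that the restriction of $\mu$ to each $\D_s$ belongs to $\cM_s$, and such that for some distribution $\rho$ on $\Omega'$ each $\mu_s$, $s\in P_0$, is the distribution of $\omega(s)$ under $\rho$. These are fractional solutions of $\Q$. A pattern on $\Q$ is \emph{confined} if its vertices lie in a single $\D_s$.

\begin{lem}\label{lem:glue}
For $L$-gluable data, the following hold.
\begin{enumerate}
\item[(i)] For each $\omega\in\Omega'$, some element of $\cG$ forces all the pins $(s,\omega(s))$, $s\in P_0$.
\item[(ii)] Every element of any $\cM_s$ extends to an element of $\cG$.
\item[(iii)] Every pattern with at most $L$ pins that is not confined, and is witnessed by an element of $\cG$, is forced by an element of $\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
By (G1) and convexity, the marginals at $s$ of the elements of $\cM_s$ are exactly the distributions on $C_s$. These are also exactly the distributions of $\omega(s)$ as $\rho$ varies. This proves (i) and (ii).

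For (iii), let $\mu\in\cG$, with associated distribution $\rho$, witness $f$. Let $f_s$ be the part of $f$ in $\D_s$; it has at most $L-1$ pins. Choose $s_0$ such that $\mu$ forces $f_s$ for all $s\neq s_0$. Then $\mu$ witnesses $f_{s_0}$ together with $(s_0,\supp\mu_{s_0})$. By (G2), some $\nu\in\cM_{s_0}$ forces this pattern. We can therefore choose $\rho'$, supported within $\supp\rho$, under which $\omega(s_0)$ has distribution $\nu_{s_0}$.

For $s\ne s_0$ and $a\in\supp\mu_s$, the solution $\mu$ witnesses $f_s$ together with $(s,a)$. By (G2), some $\nu^{s,a}\in\cM_s$ forces this pattern. Use $\nu$ on $\D_{s_0}$, and $\sum_a\rho'\{\omega:\omega(s)=a\}\,\nu^{s,a}$ on each other $\D_s$. The result belongs to $\cG$ and forces $f$.
\end{proof}

A pin $(x,C)$ of positive weight is \emph{anchored} if there is a $K$-closed polytope $\cM(x,C)\subseteq\cM$ such that all its elements force $(x,C)$, and every pin $(x,a)$ with $a\in C$ and positive weight is allowed by one of its elements. Since $\lambda\in\ri\cM$, pins of weight $1$ are anchored by $\cM$ itself. The next lemma extends this to lighter pins.

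\begin{lem}\label{lem:anchor}
Let $0<\tau<1$, and suppose that every pin on $\D$ of weight greater than $\tau$ is anchored. Then $\Y$ has a $K$-closed polytope $\cM'$, with $h^*\lambda\in\ri\cM'$, such that every pin on $\Y$ of weight at least $\tau$ is anchored with respect to $\cM'$ and $h^*\lambda$.
\end{lem}

\begin{proof}
The data $\Omega'=\Omega$ and $\cM_s=\cM$ are $K$-gluable, by~\eqref{eq:p} and because $\cM$ is $K$-closed. Let $\cG$ be their glued polytope. It is $K$-closed: use Lemma~\ref{lem:glue}(iii) for patterns that are not confined, and the closedness of $\cM$ with Lemma~\ref{lem:glue}(ii) for those that are. Hence
\[
\cM'=\conv\bigcup_{\varphi\in\Phi}\varphi^*\cG
\]
is $K$-closed. Now $\cG$ is a linear image of the polytope of tuples consisting of a distribution $\rho$ on $\Omega$ and elements $\nu^s\in\cM$, for $s\in P_0$, that satisfy linear compatibility equations. By~\eqref{eq:p}, the tuple with $\rho=p$ and all $\nu^s=\lambda$ satisfies these equations. Its entries are relative interior points. Lemma~\ref{lem:ri} in Appendix~\ref{app:ri} then gives $h^*\lambda\in\ri\cM'$.

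Let $(y,C)$ be a pin on $\Y$ of weight at least $\tau$, and let $\Phi_y=\{\varphi\in\Phi:\varphi(y)\in P_0\}$. For $\varphi\in\Phi_y$, put
\[
\Omega_\varphi=\{\omega\in\Omega:\omega(\varphi(y))\in C\},
\qquad C_s=\{\omega(s):\omega\in\Omega_\varphi\}.
\]
By~\eqref{eq:p}, for each $s\in P_0$ we have
\begin{equation}\label{eq:weights}
\lambda(h(s),C_s)=p\{\omega:\omega(s)\in C_s\}\ \ge\ p(\Omega_\varphi)=\lambda(h(y),C)\ \ge\ \tau.
\end{equation}
Call $s$ \emph{tight} if $\lambda(h(s),C_s)=\tau$. If $s$ is not tight, let $\cM_s=\cM(h(s),C_s)$. If $s$ is tight, let $\cM_s$ be the face of $\cM$ consisting of the solutions that force $(h(s),C_s)$.

These data are $K$-gluable. Indeed, each $a\in C_s$ has positive weight at $h(s)$. If $s$ is not tight, (G1) and (G2) follow from the definition of an anchored pin. If $s$ is tight, (G1) holds because $\cM$ is $1$-closed. To get (G2), replace the pin $(s,C')$ in the pattern by $(s,C'\cap C_s)$ and use that $\cM$ is $K$-closed. Let $\cG_\varphi\subseteq\cG$ be the glued polytope, and set
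\[
\cM'(y,C)=\conv\bigcup_{\varphi\in\Phi_y}\varphi^*\cG_\varphi\ \subseteq\ \cM'.
\]
All its elements force $(y,C)$. By~\eqref{eq:p} and Lemma~\ref{lem:glue}(i), every $(y,a)$ with $a\in C$ and positive weight is allowed by one of them.

It remains to show that $\cM'(y,C)$ is $K$-closed. Let a pattern $f$ with at most $K$ pins be witnessed by $\varphi^*\mu$, where $\mu\in\cG_\varphi$. If $\varphi(f)$ is not confined, apply Lemma~\ref{lem:glue}(iii). If it is confined to $\D_s$ and $s$ is not tight, use the closedness of $\cM_s$ and Lemma~\ref{lem:glue}(ii).

Finally, suppose that $\varphi(f)$ is confined to $\D_s$ and that $s$ is tight. Then equality holds throughout~\eqref{eq:weights}. As $p$ has full support, $\Omega_\varphi=\{\omega:\omega(s)\in C_s\}$. Measuring this set in each block, we obtain
\[
\nu(h(s),C_s)=\nu(h(y),C)
\]
for every vertex $\nu$ of $\cM$, and hence for every $\nu\in\cM$. In particular, the restriction of $\mu$ to $\D_s$, viewed as an element of $\cM$, forces $(h(y),C)$. It therefore witnesses $h(f)$ together with $(h(y),C)$. Choose $\varphi'\in\Phi$ that maps $y$ and the vertices of $f$ into $P_0$. By Lemma~\ref{lem:witness}, some $\omega\in\Omega_{\varphi'}$ satisfies $\varphi'(f)$. By Lemma~\ref{lem:glue}(i), some element of $\varphi'^*\cG_{\varphi'}$ forces $f$.
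\end{proof}

\begin{lem}\label{lem:onemore}
If every pin on $\D$ of positive weight is anchored, then $\Y$ has a $(K+1)$-closed polytope.
\end{lem}

\begin{proof}
For $\omega\in\Omega$, take $\Omega'=\{\omega\}$ and $\cM_s=\cM(h(s),\{\omega(s)\})$. These data are $(K+1)$-gluable, because a pin on $s$ that is allowed by an element of $\cM_s$ is forced by all of them. Let $\cG_\omega$ be the glued polytope. We claim that the convex hull of the polytopes $\varphi^*\cG_\omega$, for $\varphi\in\Phi$ and $\omega\in\Omega$, is $(K+1)$-closed.

Let $f$ have at most $K+1$ pins and be witnessed by $\varphi^*\mu$, where $\mu\in\cG_\omega$. If $\varphi(f)$ is not confined, apply Lemma~\ref{lem:glue}(iii). Otherwise, $h(f)$ is witnessed by an element of $\cM$. Choose $\varphi'\in\Phi$ that maps the vertices of $f$ into $P_0$. By Lemma~\ref{lem:witness}, some $\omega'$ satisfies $\varphi'(f)$, and then every element of $\varphi'^*\cG_{\omega'}$ forces $f$.
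\end{proof}

\begin{prop*}[Proposition~\ref{prop:closed} restated]
If $\X$ has a $1$-closed polytope, then for all $K,q\in\N$ some $q$-lift of $\X$ has a $K$-closed polytope.
\end{prop*}

\begin{proof}
By induction, it suffices to pass from $K$ to $K+1$. Let $\cM$ be a $K$-closed polytope on $\D$, and let $\lambda\in\ri\cM$. Let $1=\tau_1>\dots>\tau_m$ be the positive weights of pins on $\D$. Pulling $\lambda$ back to a lift creates no new weights. We may thus apply Lemma~\ref{lem:anchor} with $\tau=\tau_2,\dots,\tau_m$ in turn, each time to the lift just constructed. In the resulting lift every pin of positive weight is anchored, and Lemma~\ref{lem:onemore} applies.
\end{proof}

\section{Local distributions}\label{sec:local}

In this section we prove the second half of the lifting theorem.

\begin{prop*}[Proposition~\ref{prop:local} restated]
Let $k\ge3$ and $q\in\N$. If $\D$ has a $2k$-closed polytope, then some $q$-lift of $\D$ is accepted by $\MIX{k}$.
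\end{prop*}

Let $\cM$ be the given polytope. We identify a partial assignment $\pi$ of values in $A$ to vertices of $\D$ with its set of pairs, and also with the corresponding pattern. Let $\cF$ be the set of partial assignments with $|\pi|\le2k$ that are forced by an element of $\cM$. It contains $\emptyset$ and is closed under subsets. For each $\pi\in\cF$, choose a rational $\mu^\pi\in\cM$ forcing $\pi$. Since $\cM$ is $2k$-closed,
\begin{equation}\label{eq:extend}
\pi\subseteq\pi'\in\cF,\quad|\pi|<2k,\quad\mu^{\pi'}_y(b)>0
\qquad\Longrightarrow\qquad\pi\cup\{(y,b)\}\in\cF.
\end{equation}
Build $\bP_0$ from the family $(\mu^\pi)_{\pi\in\cF}$. Set
\[
d(\pi)=\min(k,\,2k-|\pi|),\qquad
\cF_j=\{\pi\in\cF:\dom\pi\subseteq\{x_{j+1},\dots,x_n\}\}.
\]
An assignment $f:S\to A$ on a subset of a picture is \emph{$\pi$-admissible} if it is a partial homomorphism and $\pi\cup\{(h(s),f(s))\}\in\cF$ for all $s\in S$. In particular, $f$ then takes the value $\pi(y)$ on all vertices of $S$ over $y\in\dom\pi$. If $\pi\subseteq\pi'$, every $\pi'$-admissible assignment is $\pi$-admissible.

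We shall build a tower and, for all $j$ and $\pi\in\cF_j$, a $d(\pi)$-family $T^\pi$ on $\bP_j$ with the properties below. In them, $\pi'$ ranges over the members of $\cF_j$ that contain $\pi$.
\begin{enumerate}
\item[(I1)] $T^\pi$ is invariant under $G_j$, and its measures are supported on $\pi$-admissible assignments.
\item[(I2)] If $|S|\le k-|\pi|$, then $T^\pi_S\ge0$, and $\supp T^{\pi'}_S\subseteq\supp T^\pi_S$ whenever $d(\pi')\ge|S|$.
\item[(I3)] If $|\pi|\le k$, then $T^\pi$ is semidefinite. If $|\pi|=k$ and $T^\pi[\ell^2]=0$, then $T^{\pi'}[\ell]=0$ whenever $d(\pi')\ge1$.
\end{enumerate}
This will prove the proposition: $T^\emptyset$ shows that $\MIX{k}$ accepts $\bP_n$, which is a $q$-lift of $\D$ by Lemma~\ref{lem:ramsey}.

On $\bP_0$, let $T^\pi$ consist of the marginals of the random homomorphism $\omega$ chosen uniformly from the union of the blocks $\pi'\supseteq\pi$. Then (I1) follows from (B3) and~\eqref{eq:extend}. Properties (I2) and (I3) hold because $T^\pi$ comes from a probability distribution whose support contains that of the distribution defining $T^{\pi'}$.

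For the inductive step, write $x=x_j$, $\bP=\bP_{j-1}$, $\bP'=\bP_j$, and $G=G_{j-1}$. We keep the letter $T$ for the families on $\bP$, and use $U$ for those to be built on $\bP'$. Let $\pi\in\cF_j$. There is nothing to do if $d(\pi)=0$, so assume $d(\pi)\ge1$. Write $\pi a=\pi\cup\{(x,a)\}$. By (I1) and the transitivity of $G$ on $\Sigma$, all vertices of $\Sigma$ have the same signed marginal $\lambda^\pi$ under $T^\pi$, and it is supported on
\[
A_\pi=\{a\in A:\pi a\in\cF\}.
\]
For $a\in A_\pi$ we have $\pi a\in\cF_{j-1}$, and $T^{\pi a}$ gives every vertex of $\Sigma$ the value $a$. Its degree is $d^+(\pi)=\min(k,2k-|\pi|-1)$. This equals $d(\pi)$ if $|\pi|<k$, and $d(\pi)-1$ otherwise. Sums over $a$ below range over $A_\pi$.

\paragraph{The density}
By (I3), there is a constant $c$ such that
\begin{equation}\label{eq:dominate}
\sum_a|\lambda^\pi(a)|\;T^{\pi a}[\ell]^2\le c\,T^\pi[\ell^2]
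\qquad\text{for all }\ell\in L(\bP)\text{ and }\pi\in\cF_j\text{ with }|\pi|=k.
\end{equation}
Indeed, a linear functional that vanishes on the kernel of a semidefinite form on a finite-dimensional space has its square bounded by a multiple of that form. Choose a rational $w=w_j\in(1/2,1)$ so close to $1$ that the following hold.
\begin{enumerate}
\item[(W1)] If $\pi\in\cF_j$, $S\subseteq P$, and $1\le|S|\le k-|\pi|$, then $w^2T^\pi_S+(1-w^2)\sum_a\lambda^\pi(a)T^{\pi a}_S$ is nonnegative and has the same support as $T^\pi_S$.
\item[(W2)] $c(1-w)<1$.
\end{enumerate}
Condition (W1) can be met by (I2). Both conditions refer only to $\bP$, so $w$ is fixed before $N$.

\paragraph{The new families}
Let $S\subseteq P'$ with $|S|\le d(\pi)$, and put $S_\kappa=\{s\in P\setminus\Sigma:(\kappa,s)\in S\}$. Call $S$ \emph{local} if it lies in one copy, and \emph{regular} if $|S_\kappa|\le d^+(\pi)$ for every $\kappa$. A set that is not local meets each copy in at most $|S|-1\le d^+(\pi)$ vertices, so it is regular. A set that is not regular consists of $d(\pi)$ private vertices of one copy, and it can occur only if $|\pi|\ge k$.

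For regular $S$, we define signed measures $U^{\pi,0}_S,\dots,U^{\pi,N}_S$ on $A^S$, called the \emph{modes}. We describe them in the language of sampling. This is shorthand for taking products and images of signed measures of total mass $1$.

\smallskip\noindent\emph{Mode $0$.} Draw $a$ from $\lambda^\pi$ and give it to all vertices of $S\cap H$. Independently for each $\kappa$, draw the values of the private vertices of $S$ in the copy $\kappa$ from $T^{\pi a}_{S_\kappa}$.

\smallskip\noindent\emph{Mode $i\in[N]$.} Consider the set
\[
S^{(i)}=\{u_i:u\in S\cap H\}\ \cup\bigcup_{\kappa\text{ active at }i}\kappa_iS_\kappa\ \cup\ \{\kappa_i:\kappa\text{ frozen at }i,\ S_\kappa\ne\emptyset\}\ \subseteq P,
\]
which has at most $|S|$ elements. Draw $f$ from $T^\pi_{S^{(i)}}$. Give $u\in S\cap H$ the value $f(u_i)$. If $\kappa$ is active at $i$, give $(\kappa,s)\in S$ the value $f(\kappa_is)$. Independently for each $\kappa$ that is frozen at $i$ and has $S_\kappa\neq\emptyset$, draw the values of its private vertices in $S$ from $T^{\pi a}_{S_\kappa}$, where $a=f(\kappa_i)\in A_\pi$.

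\smallskip
For regular $S$, set
\begin{equation}\label{eq:U}
U^\pi_S=\frac{\alpha}{N}\sum_{i=1}^NU^{\pi,i}_S+(1-\alpha)\,U^{\pi,0}_S,
\qquad
\alpha=\begin{cases}w&\text{if }|\pi|<k,\\ 1/w&\text{if }|\pi|\ge k.\end{cases}
\end{equation}
If $S=e_\kappa(S')$ is not regular, set $U^\pi_S=T^\pi_{S'}$. Here and below, we identify $S'$ with $S$ through $e_\kappa$. The next lemma contains the cancellation announced in Section~\ref{sec:overview}.

\begin{lem}\label{lem:cancel}
$U^\pi$ is a $d(\pi)$-family. For every local set $S=e_\kappa(S')$ with $|S|\le d(\pi)$,
\begin{equation}\label{eq:local}
U^\pi_S=\begin{cases}
w^2\,T^\pi_{S'}+(1-w^2)\sum_a\lambda^\pi(a)\,T^{\pi a}_{S'}&\text{if }|\pi|<k,\\[3pt]
T^\pi_{S'}&\text{if }|\pi|\ge k.
\end{cases}
\end{equation}
\end{lem}

\begin{proof}
We may assume in~\eqref{eq:local} that $S$ is regular. If $\kappa$ is active at $i$, then mode $i$ reads $T^\pi$ on $\kappa_iS'$, which gives $T^\pi_{S'}$ by invariance. If $\kappa$ is frozen at $i$, then mode $i$ draws $a$ from $\lambda^\pi$, gives it to $S\cap H$, and draws the private values from $T^{\pi a}$. This is the measure $U^{\pi,0}_S$. As $\kappa$ is active at exactly $wN$ coordinates,
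\[
U^\pi_S=\alpha w\,T^\pi_{S'}+(1-\alpha w)\,U^{\pi,0}_S.
\]
If $|\pi|\ge k$, the second term vanishes. If $|\pi|<k$, then $T^{\pi a}_{S'}$ is defined and gives the value $a$ to $S'\cap\Sigma$, so $U^{\pi,0}_S=\sum_a\lambda^\pi(a)T^{\pi a}_{S'}$. This proves~\eqref{eq:local}.

Subsets of regular sets are regular, and each mode is consistent under marginalisation because the families $T^\pi$ and $T^{\pi a}$ are. For a set that is not regular, consistency with its subsets follows from the second case of~\eqref{eq:local}.
\end{proof}

\begin{lem}\label{lem:I1}
The families $U^\pi$ satisfy (I1).
\end{lem}

\begin{proof}
Let $(\gamma,g)\in G_j$, where $\gamma=(g_1,\dots,g_N;\sigma)$. By~\eqref{eq:action}, it replaces the set $S^{(i)}$ in mode $i$ by the set $g_iS^{(i)}$ in mode $\sigma(i)$, and it replaces each $S_\kappa$ by $gS_\kappa$. Since $T^\pi$ and $T^{\pi a}$ are $G$-invariant, it carries mode $i$ to mode $\sigma(i)$ and preserves mode $0$. Together with~\eqref{eq:local}, this proves invariance.

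For local $S$, admissibility follows from~\eqref{eq:local}, because copies are induced substructures by Lemma~\ref{lem:step}. Suppose that $S$ is not local. Every vertex and every constraint lies in a copy, so it suffices to check admissibility on the intersection $e_\kappa(S')$ of $S$ with each copy. We have $|S'|\le d^+(\pi)$, and we may assume $S'\ne\emptyset$. Consider an assignment in the support of some mode. If this is a mode $i\in[N]$ at which $\kappa$ is active, the assignment on $S'$ comes from a $\pi$-admissible assignment on $\kappa_iS'$. Otherwise, for some $a\in A_\pi$, it equals $a$ on $S'\cap\Sigma$ and belongs to $\supp T^{\pi a}_{S_\kappa}$ on the private part. The measure $T^{\pi a}_{S'}$ is supported on assignments equal to $a$ on $S'\cap\Sigma$, and its private marginal is $T^{\pi a}_{S_\kappa}$. So our assignment belongs to $\supp T^{\pi a}_{S'}$, and it is $\pi a$-admissible.
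\end{proof}

\begin{lem}\label{lem:I2}
The families $U^\pi$ satisfy (I2).
\end{lem}

\begin{proof}
Let $1\le|S|\le k-|\pi|$, so that $\alpha=w$. Let $\pi'\supseteq\pi$ belong to $\cF_j$, with $d(\pi')\ge|S|$.

Suppose first that $S=e_\kappa(S')$ is local. By~\eqref{eq:local} and (W1), $U^\pi_S$ is nonnegative and has support $\supp T^\pi_{S'}$. By~\eqref{eq:local} again, $U^{\pi'}_S$ is a linear combination of measures $T^{\pi''}_{S'}$ with $\pi''\supseteq\pi$. Their supports lie in $\supp T^\pi_{S'}$, by (I2) for $\bP$.

Now suppose that $S$ is not local. Then $|S^{(i)}|\le k-|\pi|$ and $|S_\kappa|\le|S|-1\le k-|\pi a|$. By (I2) for $\bP$, all the measures $\lambda^\pi$, $T^\pi_{S^{(i)}}$, and $T^{\pi a}_{S_\kappa}$ used in the modes are nonnegative. The coefficients in~\eqref{eq:U} are positive. Hence $U^\pi_S\ge0$, and its support contains every assignment that some mode can produce from elements of the supports of these measures. Again by (I2) for $\bP$, these supports contain those of $\lambda^{\pi'}$, $T^{\pi'}_{S^{(i)}}$, and $T^{\pi'a}_{S_\kappa}$, respectively; for the last of these, note that $\pi a\subseteq\pi'a$. So the support of every mode for $\pi'$ lies in $\supp U^\pi_S$.
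\end{proof}

\begin{lem}\label{lem:I3}
The families $U^\pi$ satisfy (I3).
\end{lem}

\begin{proof}
Let $|\pi|\le k$. Then $d^+(\pi)\ge k-1\ge2$, so all sets with at most two elements are regular. Take $\ell\in L(\bP')$. Let $\ell_\kappa\in L(\bP)$ be its part on the private vertices of the copy $\kappa$. For $a\in A_\pi$, put
\[
m_\kappa(a)=T^{\pi a}[\ell_\kappa],\qquad
M(a)=\sum_{u\in H}\ell_u(a)+\sum_\kappa m_\kappa(a).
\]
Set $m_\kappa(a)=0$ for $a\notin A_\pi$, and let
\[
V_\kappa=\sum_a\lambda^\pi(a)\bigl(T^{\pi a}[\ell_\kappa^2]-m_\kappa(a)^2\bigr).
\]
For $i\in[N]$, define $\ell^{(i)}\in L(\bP)$ as follows. Place $\ell_u$ at the vertex $u_i$, for each $u\in H$. If $\kappa$ is active at $i$, place each $\ell_{(\kappa,s)}$ at $\kappa_is$. If $\kappa$ is frozen at $i$, place $m_\kappa$ at $\kappa_i$. Functions placed at the same vertex are added.

The private values in different frozen copies are drawn independently, so
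\[
U^{\pi,i}[\ell^2]=T^\pi[(\ell^{(i)})^2]+\sum_{\kappa\text{ frozen at }i}V_\kappa,
\qquad
U^{\pi,0}[\ell^2]=\sum_a\lambda^\pi(a)M(a)^2+\sum_\kappa V_\kappa.
\]
Writing $E=\frac1N\sum_{i}T^\pi[(\ell^{(i)})^2]$, which is nonnegative, we obtain
\begin{equation}\label{eq:square}
U^\pi[\ell^2]=\alpha E+(1-\alpha)\sum_a\lambda^\pi(a)M(a)^2+(1-\alpha w)\sum_\kappa V_\kappa.
\end{equation}
If $|\pi|<k$, then $\alpha=w$, $\lambda^\pi\ge0$, and every $T^{\pi a}$ is semidefinite. All three terms in~\eqref{eq:square} are then nonnegative.

Let $|\pi|=k$, so that the last term vanishes. The family $T^{\pi a}$ is $G$-invariant and gives the value $a$ to all of $\Sigma$. Therefore
\begin{equation}\label{eq:M}
M(a)=T^{\pi a}[\ell^{(i)}]\qquad\text{for every }i\in[N].
\end{equation}
By~\eqref{eq:dominate}, it follows that $\sum_a|\lambda^\pi(a)|M(a)^2\le cE$. Hence, by (W2),
\[
U^\pi[\ell^2]\ \ge\ \frac{1-c(1-w)}{w}\,E\ \ge\ 0.
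\]

Suppose, finally, that $U^\pi[\ell^2]=0$, and let $\pi'\supseteq\pi$ belong to $\cF_j$, with $d(\pi')\ge1$. Then $T^\pi[(\ell^{(i)})^2]=0$ for all $i$. By (I3) for $\bP$ and~\eqref{eq:M}, we get $T^{\pi'}[\ell^{(i)}]=0$ for all $i$ and $M(a)=0$ for all $a\in A_\pi$. Note that $\lambda^{\pi'}$ is supported on $A_{\pi'}\subseteq A_\pi$. Since $|\pi'|\ge k$, formula~\eqref{eq:local} gives
\[
U^{\pi'}[\ell]=\sum_a\lambda^{\pi'}(a)\sum_{u\in H}\ell_u(a)+\sum_\kappa T^{\pi'}[\ell_\kappa].
\]
Each line is active at a fraction $w$ of the coordinates, so
\[
\frac1N\sum_{i=1}^NT^{\pi'}[\ell^{(i)}]=w\,U^{\pi'}[\ell]+(1-w)\sum_a\lambda^{\pi'}(a)M(a).
\]
The left-hand side and the last sum are zero, whence $U^{\pi'}[\ell]=0$.
\end{proof}

Lemmas~\ref{lem:cancel}--\ref{lem:I3} complete the inductive step, and with it the proof of Proposition~\ref{prop:local}.

\section{The collapse and its limits}\label{sec:collapse}

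\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We may assume $k\ge3$, as acceptance by a level implies acceptance by the lower ones. Since $\SBLP$ accepts $\X$, it has a $1$-closed polytope. By Proposition~\ref{prop:closed}, some $q$-lift $\D$ of $\X$ has a $2k$-closed polytope. By Proposition~\ref{prop:local}, some $q$-lift of $\D$ is accepted by $\MIX{k}$. This is also a $q$-lift of $\X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a family $T$ shows that $\SA^{r+1}$ accepts $\X$, and put $A_x=\supp T_{\{x\}}$. For $a\in A_x$, the marginals of $T$ conditioned on $x$ having the value $a$ form a fractional solution. It forces $(x,a)$ and is supported in the sets $A_y$. So $\SBLP$ accepts $\X$, which shows that (1) implies (2). The implications from (2) to (3) and from (3) to (4) are clear.

Assume (4), and let $\SBLP$ accept $\X$. By Theorem~\ref{thm:lift}, some $|B|$-lift $\Y$ of $\X$ is accepted by $\MIX{k}$. Then $\Y\to\B$, and hence $\X\to\B$. This proves (1).
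\end{proof}

We record three consequences. For the last one, divide the arguments of an $mn$-ary function into $n$ blocks of size $m$. A tuple is a \emph{palette tuple} if every value occurring in it fills some block entirely. The function is \emph{palette symmetric} if its value on any palette tuple is unchanged by permutations within the blocks. Zhuk~\cite[Table~1]{Zhuk25} proved that $\SBLP$ solves a finite $\PCSP(\A,\B)$ if and only if, for all $m$ and $n$, there is a palette symmetric homomorphism $\A^{mn}\to\B$.

\begin{cor}\label{cor:consequences}
For finite templates, the following hold.
\begin{enumerate}
\item[(i)] Every PCSP of bounded width is solved by $\SBLP$.
\item[(ii)] The templates that are solved by no level of the mixed hierarchy form a recursively enumerable set.
\item[(iii)] Some level of the mixed hierarchy solves $\PCSP(\A,\B)$ if and only if there are palette symmetric homomorphisms $\A^{mn}\to\B$ for all $m$ and $n$.
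\end{enumerate}
\end{cor}

\begin{proof}
The supports of a solution of $\SA^k$ form a nonempty set of partial homomorphisms that is closed under restrictions and has the extension property up to $k$. So $\SA^k$ solves every PCSP that $k$-consistency solves, and (i) follows from Theorem~\ref{thm:main}. For (ii), search for an instance that $\SBLP$ accepts and that does not map to $\B$. Part (iii) combines Theorem~\ref{thm:main} with Zhuk's theorem.
\end{proof}

\begin{rem}
The finiteness of $\B$ is necessary. Let $\A=\K_3$, and let $\B$ be the disjoint union of all finite instances accepted by $\SA^4$, one from each isomorphism class. By construction, $\SA^4$ solves $\PCSP(\A,\B)$. The clique $\K_4$ is connected and is rejected by $\SA^4$, so it does not map to $\B$. It is accepted by $\SBLP$, as in Example~\ref{ex:clique}.
\end{rem}

\begin{rem}
There is no analogous collapse for the affine integer relaxation. The CSP associated with the dihedral group of order $8$ is not solved by the singleton version of $\BLP$ combined with that relaxation~\cite{Zhuk25}, but it is solved by the second affine level~\cite{BHZ26}. In our proof, the cancellation in~\eqref{eq:U} requires division by $wN$, which is not available over the integers.
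\end{rem}

\begin{rem}
Two questions are left open. First, the mixed hierarchy imposes nonnegativity only on squares of linear functions, and we do not know whether the collapse extends to the full sum-of-squares hierarchy. For squares of higher degree, the terms corresponding to $V_\kappa$ in~\eqref{eq:square} depend on the mode and no longer cancel. Second, our lifts are very large. It would be interesting to know how fast the required level must grow with the size of the instance when $\SBLP$ fails.
\end{rem}

\appendix
\section{Relative interiors}\label{app:ri}

The following standard facts were used in the proof of Lemma~\ref{lem:anchor}.

\begin{lem}\label{lem:ri}
Let $\cM,\cM_1,\dots,\cM_t$ be polytopes.
\begin{enumerate}
\item[(i)] If $z\in\ri\cM$ lies in an affine subspace $W$, then $z\in\ri(\cM\cap W)$.
\item[(ii)] A linear map sends $\ri\cM$ into the relative interior of the image of $\cM$.
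\item[(iii)] If $z_i\in\ri\cM_i$ for all $i$, then $(z_1,\dots,z_t)\in\ri(\cM_1\times\dots\times\cM_t)$.
\item[(iv)] If $z\in\ri\cM_i$ for all $i$, then $z\in\ri\conv(\cM_1\cup\dots\cup\cM_t)$.
\end{enumerate}
\end{lem}

\begin{proof}
A point $z$ of a convex set lies in its relative interior if and only if, for every point $z'$ of the set, $z+\varepsilon(z-z')$ belongs to the set for all sufficiently small $\varepsilon>0$. Parts (i)--(iii) follow directly. For (iv), write $z'=\sum_i\theta_iz'_i$ as a convex combination of points $z'_i\in\cM_i$. Then $z+\varepsilon(z-z')=\sum_i\theta_i\bigl(z+\varepsilon(z-z_i')\bigr)$.
\end{proof}

\end{document}
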